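# A real-analytic Jordan curve in ℝ³ bounding a continuum of embedded minimal disks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a regular real-analytic Jordan curve in $\mathbb R^3$ that bounds a one-parameter family of distinct embedded minimal disks. This gives a negative answer to the finiteness question for the classical Plateau problem, for both smooth and real-analytic curves.

## 1. Introduction

Douglas and Radó proved that a Jordan curve in $\mathbb R^3$ bounds a minimal disk. The classical finiteness problem asks whether a smooth, or real-analytic, Jordan curve bounds only finitely many; see [8], [17, pp. 252, 379] and [5]. We show that finiteness fails, even for embedded disks.

**Theorem.** *There are a regular real-analytic Jordan curve $\Gamma\subset\mathbb R^3$ and conformal harmonic embeddings*
$$\Sigma_t:\overline{\mathbb D}\to\mathbb R^3,\qquad \Sigma_t(\partial\mathbb D)=\Gamma,\qquad t\in\mathbb R/2\pi\mathbb Z,$$
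*whose images are pairwise distinct. The map $t\mapsto\Sigma_t\in C^2(\overline{\mathbb D},\mathbb R^3)$ is real-analytic.*

**Previous results.** The main known finiteness theorems cover:

- generic curves (Böhme–Tromba [6]);
- real-analytic curves of total curvature at most $6\pi$ (Beeson [2], extending Nitsche);
- least-area disks with real-analytic boundary (Tomi [18]);
- least-area oriented surfaces with smooth boundary (Hardt–Simon [13]).

Tomi's method needs the absence of boundary branch points. Gao [9] recently proved this for least-area disks with $C^{1,\alpha}$ boundary; see also Guo [12]. A claimed finiteness theorem for relative minima has been withdrawn [3].

Infinite families were known for curves with a singular point [8], for a curve in $\mathbb R^4$ (Morgan [14]), for systems of four or three circles in $\mathbb R^3$ (Morgan [15], Gulliver–Hildebrandt [11]), and for a great circle in $S^3$ (see Bernstein–Ketover [4]). The continua in [11, 14, 15] arise by rotating one surface. That mechanism is unavailable for a single Jordan curve in $\mathbb R^3$, since a rotation-invariant one is a circle.

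By [18], our disks cannot all be relative minima of area. We do not settle the finiteness problem for relative minima.

**Outline.** We start with a planar disk having $k$ boundary branch points. Lifting its boundary to height of order $\lambda$ replaces each branch point by a small half of Enneper's surface, which can slide along the boundary. We choose the height so that a closed loop of sliding motions consists of solutions up to an error $O(\lambda^{3k})$.

A Newton iteration on the boundary curve removes this error. For real $t$ the linearized equation is infinitely smoothing. We therefore continue the family to complex $t$, until a critical value of the boundary parametrization reaches the edge of the domain where the curve is holomorphic. There the linearized equation is an Abel equation, which can be inverted.

The motions of branch points are the forced Jacobi fields of [6]. For the half-Enneper model see White [19]. Variation formulas of the type (4.2), and an Abel transform, are used for a different purpose in [12]. Making a reduced functional constant by a Newton scheme follows the constructions of Zoll metrics by Guillemin [10] and Ambrozio–Marques–Neves [1].

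**Conventions.** Let $\mathbb T=\mathbb R/2\pi\mathbb Z\subset\mathcal C=\mathbb C/2\pi\mathbb Z$. We write points of the punctured disk as $z=e^{i\theta}$ with $\operatorname{Im}\theta\ge0$. The product $\langle\cdot,\cdot\rangle$ is complex bilinear. A function is *real* if it commutes with conjugation.

We choose a large odd integer $k$, and then a small $\lambda>0$. All statements are for $\lambda$ sufficiently small in terms of $k$. Constants $K$ are independent of $k$ and $\lambda$. Constants $C$, and those in $O(\cdot)$, may depend on $k$. **The integers $D,N_0,N,N_1$ below do not depend on $k$.**

## 2. An oval and a family of contours

Nothing in this section depends on $k$ or $\lambda$. For a small fixed $\varepsilon>0$, the curve $Y(t)=e^{it}+\varepsilon e^{-2it}$ in $\mathbb R^2$ is strictly convex. Extend its two components holomorphically to obtain $Y:\mathcal C\to\mathbb C^2$.

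**Lemma 1.**

(a) *There is a real quartic polynomial $P$ with $P\circ Y=0$ and $\nabla P\ne0$ on $Y(\mathbb T)$.*

(b) *On $|\operatorname{Im}t|\le\frac12$, the functions $e^{\pm it}$ are uniform limits of polynomials in $Y(t)$.*

(c) *For each $t\in\mathbb T$ there is a real linear form $\ell$ with $(\ell\circ Y)'(t)>|(\ell\circ Y)'(t')|$, where $t'\ne t$ is the other point of $\mathbb T$ with $\ell(Y(t'))=\ell(Y(t))$.*

*Proof.* (a) For $Z\in\mathbb R^2=\mathbb C$ put $v=(|Z|^2-1-\varepsilon^2)/2\varepsilon$. On the curve, $v=\cos3t$. Take
$$P=2\varepsilon\big[(1+3\varepsilon^2)v+3\varepsilon+\varepsilon^3(2v^2-1)-\operatorname{Re}Z^3\big]=|Z|^2-1+O(\varepsilon).$$

(b) The pair $Y_1\pm iY_2$ is the image of $(e^{it},e^{-it})$ under $(a,b)\mapsto(a+\varepsilon b^2,b+\varepsilon a^2)$. This map has a holomorphic inverse on the bidisk of radius $3$.

(c) For $t'=t+2d$ with $0<d<\pi$, direct calculation gives
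$$\det\big(Y(t')-Y(t),\,Y'(t)+Y'(t')\big)=-8\varepsilon\sin(3t+3d)\sin^3d.$$
Choose $d$ making this negative, and take $\ell=-\det(Y(t')-Y(t),\cdot)$. Convexity gives $\ell(Y'(t))>0>\ell(Y'(t'))$, and the sum of these two numbers is positive. ∎

Condition (c) is open. We can therefore divide $\mathbb T$ into finitely many short closed arcs $I_j$, $j\in J$, such that one unit form $\ell_j$ satisfies (c) throughout $I_j$. We take the $\ell_j$ distinct, with angles equal to $2\pi$ times rationals of odd denominator.

**Lemma 2.** *After replacing $Y$ by a large multiple, and rescaling $P$ accordingly, there are a small $\rho>0$ and smooth functions $R_j:\mathbb R\to[10,\infty)$, with $|R_j'|\le\frac1{100}$ and $R_j(v)\to\infty$ as $|v|\to\infty$, for which the following holds. Put $\sigma_j=\ell_j\circ Y$, $\mathcal N=\{|\operatorname{Im}t|\le2\rho\}$ and*
$$\mathcal T_0=\{t\in\mathcal N:\ |\operatorname{Im}\sigma_j|<R_j(\operatorname{Re}\sigma_j)+\tfrac23\ \text{ for all }j\in J\}.$$
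*Then $\mathcal T_0=\{|\operatorname{Im}t|<a(\operatorname{Re}t)\}$ for a Lipschitz function $0<a<\frac32\rho$. Its upper boundary consists of smooth arcs $E_j$, and consecutive arcs meet transversally. On $\overline{\mathcal T_0}$, the $j$th inequality becomes an equality exactly on $E_j$ and its conjugate. Near $E_j$, the map $\sigma_j$ is injective and $\operatorname{Im}\sigma_j>10$.*

*Proof.* First use the unscaled $Y$. Choose a continuous function $a_0\le1$ on $\mathbb T$, close to $1$ and smooth on each $I_j$. Require that $a_0=1$ at the endpoints of each $I_j$, with negative derivative at the left endpoint and positive derivative at the right endpoint.

Define $r_j$ on $\sigma_j(I_j)$ by $r_j\circ\sigma_j=a_0\sigma_j'$ on $I_j$. Extend it to a smooth positive function, with bounded derivative and tending to infinity, such that
$$r_j(\sigma_j(v))>a_0(v)|\sigma_j'(v)|\qquad(v\notin I_j).$$
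Just outside $I_j$, any smooth extension works because of the corners of $a_0$. Near the other preimage of $\sigma_j(I_j)$, the inequality follows from (c). Elsewhere we take $r_j$ large.

Write $t=v+i\rho w$ with $|w|\le2$. As $\rho\to0$, the inequalities $\pm\rho^{-1}\operatorname{Im}\sigma_j<r_j(\operatorname{Re}\sigma_j)$ converge smoothly to $\pm w\sigma_j'(v)<r_j(\sigma_j(v))$. The limiting region is $|w|<a_0(v)$. It has the stated boundary structure, which persists for small $\rho$ by transversality. Fix such a $\rho$, replace $Y$ by $MY$ with $M$ large, and put $R_j(v)=M\rho\,r_j(v/M)-\frac23$. ∎

We take $\rho<\frac14$ so small that $\nu(t)=\nabla P(Y(t))$ satisfies $\langle\nu,\nu\rangle\ne0$ on $\mathcal N$. Put
$$Q(\zeta)=\zeta^3/3+\zeta,\qquad d_j^\pm(x)=R_j(\operatorname{Re}x)\mp\operatorname{Im}x.$$

**Lemma 3.** *There are embeddings $u\mapsto\zeta_j(t,u)$ of $\mathbb R$ in $\mathbb C$, smooth in $(t,u)\in\mathcal N\times\mathbb R$, with $\zeta_j(\bar t,u)=\overline{\zeta_j(t,u)}$. They satisfy $\zeta_j=u$ when $t$ is real or $|u|\ge u_0$, for a fixed $u_0$. The paths $X_j^0=\sigma_j+Q(\zeta_j)$ and the points $\tau_j^0(t)=X_j^0(t,0)$ have these properties:*

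(a) *If $\operatorname{Im}\sigma_j\ge1$ and $|u|\le\frac14$, then $\zeta_j=u-i$, $\ \tau_j^0=\sigma_j-\frac23i$ and $X_j^0=\tau_j^0-iu^2+u^3/3$.*

(b) *If $\operatorname{Im}\sigma_j\ge1$ and $|u|\le\frac12$, then $d_j^+(X_j^0)\ge d_j^+(\tau_j^0)+u^2/2$.*

(c) *If $\operatorname{Im}\sigma_j\le4$ or $|u|\ge\frac12$, then $d_j^+(X_j^0)\ge1$.*

*Proof.* Fix an even cutoff $\beta$, nonincreasing in $|u|$, equal to $1$ for $|u|\le\frac14$ and to $0$ for $|u|\ge\frac12$. Let $b$ be a smooth odd nondecreasing function of $\operatorname{Im}\sigma_j$, equal to $1$ on $[1,\infty)$. Define
$$\operatorname{Re}X_j^0=\operatorname{Re}\sigma_j+u^3/3+u(1-b^2\beta(u)),$$
$$\operatorname{Im}X_j^0=\beta(u)\big(\operatorname{Im}\sigma_j-b+b^3/3-bu^2\big)+(1-\beta(u/u_0))\operatorname{Im}\sigma_j .$$
Then $X_j^0-\sigma_j$ equals $Q(u-ib)$ for $|u|\le\frac14$ and $Q(u)$ for $|u|\ge u_0$. Its real part vanishes at $u=0$ and has positive derivative for $u\ne0$.

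Lift this path by the branch of $Q^{-1}$ on $\mathbb C\setminus\pm i[\frac23,\infty)$ that preserves $\mathbb R$. The lift $\zeta_j$ equals $u-ib$ near $0$, so it is a smooth embedding. This proves (a).

In case (b), $\operatorname{Im}X_j^0\le\operatorname{Im}\tau_j^0-u^2$ and $|\operatorname{Re}(X_j^0-\tau_j^0)|\le5u^2$, which gives the claim. Property (c) follows from $R_j\ge10$ and $R_j\to\infty$ if $u_0$ is large. ∎

## 3. A planar disk with boundary branch points

Let $k\ge11$ be an odd multiple of the denominators chosen above. Put
$$\theta_j=2\pi j/k,\qquad \ell_j(y)=y_1\cos\theta_j+y_2\sin\theta_j\qquad(j\in\mathbb Z/k).$$
Relabel so that $J\subset\mathbb Z/k$. Since $k$ is odd, no two of these forms are proportional. Hence their $n$th powers span the homogeneous polynomials of degree $n$ for every $n<k$.

Consider the regular plane curve
$$\gamma_0(x)=e^{ix}\Big(1-\frac{2}{k+1}e^{ikx}\Big),\qquad \gamma_0'(x)=ie^{ix}(1-2e^{ikx}).$$
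Note that $|\gamma_0'(\theta_j)|=1$.

**Lemma 4.** *There are a function $f$ holomorphic near $\overline{\mathbb D}$ and an increasing analytic homeomorphism $x_0$ of $\mathbb T$ with $f(e^{i\theta})=\gamma_0(x_0(\theta))$. The only zeros of $f'$ in $\overline{\mathbb D}$ are double zeros at the points $e^{i\theta_j}$. For a constant $c>0$ independent of $j$,*
$$x_0=\theta_j+\zeta^3/3+O(\zeta^4),\qquad \zeta=(\theta-\theta_j)/c.$$

*Proof.* On $[0,\pi/k]$, the modulus $|\gamma_0|$ increases strictly. Also $|\arg\gamma_0|<\pi/k$ except at the right endpoint, because $\arcsin\frac2{k+1}<\frac\pi k$. This arc and the two segments joining its ends to $0$ therefore bound a Jordan domain $\Omega$ in the wedge $|\arg w|<\pi/k$. Its angles at $0$, $\gamma_0(0)$ and $\gamma_0(\pi/k)$ are $\pi/k$, $3\pi/2$ and $\pi/2$.

Map the sector $\{|z|<1,\ 0<\arg z<\pi/k\}$ conformally onto $\Omega$, sending $0,1,e^{i\pi/k}$ to these vertices. Reflection in the radii extends the map to $\overline{\mathbb D}$. Locally, $x_0=\gamma_0^{-1}\circ f$ is holomorphic in $\theta$ and real on the real axis, so it extends by reflection too. The angles give the orders of vanishing. ∎

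For a real trigonometric polynomial $V$, let $h$ be the harmonic extension of $V\circ x_0$. Call $V$ *admissible* if $(f,h):\overline{\mathbb D}\to\mathbb R^3$ is injective and
$$h=h(\theta_j)+\operatorname{Im}\zeta^2+O(|\zeta|^3)\quad\text{at every }\theta_j.\tag{3.1}$$

**Lemma 5.** *A positive multiple of $\sin kx$ is admissible. If $V$ is admissible, $V+W$ satisfies (3.1), and $\|W\circ x_0\|_{C^3}$ is small enough, then $V+W$ is admissible.*

*Proof.* For $V=\sin kx$, the function $h$ is odd across each ray $\arg z=\pi j/k$ and positive in the first sector. Its leading term at $\theta_j$ is harmonic, positive on a quadrant, and zero on the sides of that quadrant. So it is a positive multiple of $\operatorname{Im}\zeta^2$, and the multiple is the same for all $j$.

Two distinct points with the same image under $f$ lie on opposite sides of a ray $\arg z=\theta_j$, in the two adjacent sectors and off their radii. There $h$ has opposite strict signs. This proves the first claim.

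Near $\theta_j$, use the coordinate in which $x_0=\theta_j+\zeta^3/3$ exactly. Then $f$ identifies only $\zeta$ and $e^{2\pi i/3}\zeta$, for $0\le\arg\zeta\le\pi/3$. The values of $\operatorname{Im}\zeta^2$ at these points differ by at least $\frac{\sqrt3}2|\zeta|^2$. This separation survives a $C^2$-small change of $h$ with zero gradient at $\theta_j$. The remaining pairs identified by $f$ lie in a compact set of distinct pairs, so they also stay separated. ∎

## 4. The reduced energy

### 4.1. Reduction to finitely many variables

Let $\Lambda e^{in\theta}=|n|e^{in\theta}$. Douglas's functional $\mathcal D(X)=\frac12\int\langle X,\Lambda X\rangle\,d\theta$ is the Dirichlet energy of the harmonic extension of $X$. For a curve $\gamma$, we study $x\mapsto\mathcal D(\gamma\circ x)$ on maps $x$ of degree one. We do not impose monotonicity.

For $\gamma=\gamma_0$, this functional is a constant (the signed area) plus $2\int|w_{\bar z}|^2$, where $w$ is the harmonic extension of $\gamma_0\circ x$. Writing $f'=(z^k-1)^2e^{\phi}$ with $\phi$ holomorphic near $\overline{\mathbb D}$, we have
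$$\gamma_0'(x_0)=-4iz^{k+1}e^\phi/m,\qquad m=x_0'/\sin^2(k\theta/2)>0.$$
Thus the map taking a real function $v$ to the negative Fourier part of $\gamma_0'(x_0)v$ is onto. Its kernel is
$$\mathcal K=\{mT:\ T\text{ a real trigonometric polynomial of degree}\le k+1\}.$$
Consequently the maps $x$ near $x_0$ for which $w$ is holomorphic form a manifold of minima. It has dimension $2k+3$, and its tangent space $\mathcal K$ is the whole kernel of the Hessian.

Choose a basis $\varphi_1,\dots,\varphi_{2k+3}$ of $\mathcal K$ ending with $x_0'$, $x_0'\cos\theta$, $x_0'\sin\theta$. For $p\in\mathbb R^{2k}$, with the convention $p_l=0$ for $l>2k$, consider
$$\langle\gamma'(x),\Lambda(\gamma\circ x)\rangle=\sum_l\mu_l\varphi_l,\qquad \int(x-x_0)\varphi_l\,d\theta=p_l.\tag{4.1}$$

**Lemma 6.** *Suppose that a real solution of (4.1) is $C^1$-close to $x_0$ and has $\mu_1=\dots=\mu_{2k}=0$. Then the harmonic extension $\Sigma$ of $\gamma\circ x$ is weakly conformal.*

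*Proof.* By Möbius invariance of $\mathcal D$, the left side of the first equation is orthogonal to $x'$, $x'\cos\theta$ and $x'\sin\theta$. Hence the last three multipliers vanish too. Then $z^2\langle\Sigma_z,\Sigma_z\rangle$ is holomorphic, real on $\partial\mathbb D$, and zero at $0$. So it vanishes. ∎

Take $\gamma=(\gamma_0,\lambda V)$, regarded as three real trigonometric polynomials. At $\lambda=0$, $p=0$, the linearization of (4.1) in $(x,\mu)$ is injective. Up to compact terms it is $|\gamma_0'(x_0)|^2\Lambda$, so it is invertible. This also holds in the spaces with norms $\sum(1+|n|)^re^{\rho_1|n|}|v_n|$, from $r=1$ to $r=0$, for small $\rho_1>0$.

The analytic implicit function theorem gives a solution $x_p$ that is holomorphic in a fixed strip and analytic in $(\lambda^2,V,p)$. Here $V$ ranges over a bounded set of polynomials of fixed degree. At $\lambda=0$ these solutions lie in the manifold of minima. Therefore
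$$F(p):=\mathcal D(\gamma\circ x_p)=\text{const}+\lambda^2G(\lambda^2,V,p),\qquad \partial F/\partial p_l=\mu_l,$$
and $G_V(p):=G(0,V,p)$ equals $\mathcal D(V\circ x_p)$, with $x_p$ taken at $\lambda=0$.

### 4.2. A residue formula

In this subsection $\lambda=0$. By the analytic normal form for an unfolding of a cubic [7], near $\theta_j$ there is a real-analytic coordinate $\zeta=\zeta(\theta,p)$ in which
$$x_p=\theta_j+s_j+\alpha_j\zeta+\zeta^3/3.$$
At $p=0$ we have $\delta s_j=\delta x(\theta_j)$ and $\delta\alpha_j=c\,\delta x'(\theta_j)$. An element of $\mathcal K$ with double zeros at all the $\theta_j$ is a combination of the last three $\varphi_l$. Hence $(s,\alpha)$ are coordinates near $p=0$.

Write $V\circ x_p=\operatorname{Re}H$ with $H$ holomorphic in the disk. Near $\theta_j$, Weierstrass division gives
$$\Psi_j:=-iH_\zeta=A_j+B_j\zeta+(\zeta^2+\alpha_j)\Psi_j^\sharp.$$
The coefficients $A_j,B_j$ are analytic in $p$ and linear in $V$. They are real, because $\operatorname{Re}H_\zeta=V'(x_p)(\zeta^2+\alpha_j)$ for real $\zeta$. Condition (3.1) says that $A_j(0)=0$ and $B_j(0)=-2$.

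**Lemma 7.** *We have*
$$dG_V=-\pi\sum_j\Big(A_jB_j\,ds_j+\tfrac12(A_j^2-\alpha_jB_j^2)\,d\alpha_j\Big).\tag{4.2}$$
*Under a variation of $p$ with $\zeta$ fixed,*
$$\delta\Psi_j=\partial_\zeta\big[(\delta s_j+\zeta\,\delta\alpha_j)\Psi_j^\sharp\big]+\sum_l(a_{jl}A_l+b_{jl}B_l),\tag{4.3}$$
*where $a_{jl},b_{jl}$ are analytic in $(\zeta,p)$ and linear in $\delta p$. If (3.1) holds, then at $p=0$*
$$\frac{\partial A_j}{\partial s_l}=-\frac{c^2}{2\sin^2((\theta_j-\theta_l)/2)}\qquad(l\ne j).\tag{4.4}$$

*Proof.* Let $f_p$ be the holomorphic extension of $\gamma_0\circ x_p$, and put $\xi=\delta x_p/x_p'=\delta f_p/\partial_\theta f_p$. This function is real on $\mathbb T$, so it is meromorphic on $\mathcal C$ by reflection. Its only poles are the zeros of the $\zeta^2+\alpha_j$. As $z\to0$ we have $\xi=O(1/z)$ and $H_\theta=O(z)$.

Since $\Lambda\operatorname{Re}H=\operatorname{Im}H_\theta$, we have
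$$\delta G_V=\int\xi\operatorname{Re}H_\theta\operatorname{Im}H_\theta\,d\theta=\frac1{4i}\int\xi\,(H_\theta^2-\widetilde H_\theta^2)\,d\theta,\qquad \widetilde H(\theta)=\overline{H(\bar\theta)}.$$
The integrand is holomorphic near $\mathbb T$. Move the contour below the poles of $\xi$, then close the first term upward and the second downward. The result is
$$\delta G_V=\frac\pi2\sum\operatorname{Res}\xi H_\theta^2\,d\theta=-\frac\pi2\sum_j\sum\operatorname{Res}\frac{(\delta s_j+\zeta\delta\alpha_j)\Psi_j^2}{\zeta^2+\alpha_j}\,d\zeta .$$
This is (4.2).

Next, $\Theta=\delta H|_\theta-\xi H_\theta$ is imaginary on $\mathbb T$ and bounded at $z=0$. By reflection it is a rational function of $z$, determined up to a constant by its principal parts. Near $\theta_j$,
$$\delta H|_\zeta=\Theta+i(\delta s_j+\zeta\delta\alpha_j)\Psi_j/(\zeta^2+\alpha_j).$$
The left side is holomorphic. So the principal parts of $\Theta$ are those of $-i(\delta s_j+\zeta\delta\alpha_j)(A_j+B_j\zeta)/(\zeta^2+\alpha_j)$. Express them by Cauchy integrals over fixed small circles and differentiate in $\zeta$. This gives (4.3).

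At $p=0$, under (3.1), the variation $\partial/\partial s_l$ gives $\Theta=ic\cot((\theta-\theta_l)/2)+\text{const}$. This proves (4.4). ∎

**Lemma 8.** *Let $V$ be admissible, $n\ge1$ and $a\in\mathbb R^k$. There is a trigonometric polynomial $W$ such that $V+W$ is admissible and*
$$G_{V+W}-G_V=\text{const}+\sum_ja_js_j^{n+1}+O(|p|^{n+2}).$$
*For every $n\ge0$ there is also a $W$ for which the derivative of $G_V$ in the direction $W$ has this form.*

*Proof.* Given real numbers $b_j$, we first arrange that
$$\Psi_j^W=b_j\zeta^{3n}+O(\zeta^{3n+1})\quad\text{at }p=0.\tag{4.5}$$
Any smooth $v$ vanishing near the $\theta_j$ has the form $W\circ x_0$ with $W$ smooth. Near $\theta_j$ it satisfies $\Psi_j^Wd\zeta=\Lambda v\,d\theta$, where
$$\Lambda v(\theta)=-\frac1{4\pi}\int \frac{v(\theta')\,d\theta'}{\sin^{2}((\theta-\theta')/2)}.$$
The functionals $(\Lambda v)^{(r)}(\theta_j)$, $r\le3n$, are linearly independent, because their kernels have different poles or pole orders. So (4.5) can be solved.

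For $n\ge1$, it can be solved with $v$ arbitrarily small in $C^3$. Indeed, let $v_0\ge0$ be a bump function on $(1,2)$. As $\eta\to0$, the function $\eta^{3n+1}v_0((\theta-\theta_j)/\eta)$ tends to zero in $C^3$. Its functional of order $3n$ at $\theta_j$ has a nonzero limit, and all its other functionals tend to zero. A fixed right inverse corrects these errors.

Finally, approximate $W$ in $C^\infty$ by trigonometric polynomials satisfying the same finitely many linear conditions (4.5).

Now give $\zeta$ weight $1$, and each $s_l,\alpha_l$ weight $3$. Let $(\Psi_j^0)$ be the part of lowest weight in the vector $(\Psi_j^W)$. By (4.3), $\Psi_j^0$ depends only on $\zeta$ and $s_j$, and
$$\partial_{s_j}\Psi_j^0=T\Psi_j^0,\qquad T\zeta^r=(r-2)\zeta^{r-3}\ \ (r\ge3),\qquad T\zeta^r=0\ \ (r<3).$$
Thus the lowest part is determined by its value at $p=0$. By (4.5), there are no terms of weight below $3n$, and the part of weight $3n$ is $b_je^{s_jT}\zeta^{3n}$. Hence
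$$A_j^W=\frac{1\cdot4\cdots(3n-2)}{n!}\,b_js_j^n+O(|p|^{n+1}),\qquad B_j^W=O(|p|^n).$$
Insert this in (4.2), using $A_j^V=O(|p|)$ and $B_j^V=-2+O(|p|)$. The part linear in $W$ is $2\pi\sum A_j^Wds_j+O(|p|^{n+1})$. The quadratic part is $O(|p|^{2n})$. Both assertions follow for a suitable choice of the $b_j$, with admissibility given by Lemma 5. ∎

### 4.3. Prescribing the reduced energy

Let $q$ range over small real polynomials in $y\in\mathbb R^2$ of degree less than $k$ with $q(0)=0$. From now on $\zeta=(\theta-\theta_j)/c$.

**Proposition 9.** *There are linear coordinates $p=(y,p')\in\mathbb R^2\times\mathbb R^{2k-2}$ and trigonometric polynomials $V_{\lambda,q}$ of fixed degree, analytic in $(\lambda^2,q)$, with $V_{0,0}$ admissible and with the following properties.*

(a) *The Hessian $\partial^2_{p'}G$ is invertible, and $\partial_{p'}G=0$ defines $p'$ as an analytic function of $(\lambda^2,q,y)$ vanishing at the origin.*

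(b) *For this $p'$,*
$$F(y,p')=\operatorname{const}(\lambda,q)+\lambda^2\big(q(y)+O(|y|^k)\big),\tag{4.6}$$
*with remainder analytic in $(\lambda^2,q,y)$.*

(c) *The corresponding solution is $x_p=x_0+\lambda^2x_1+\dot x_y+O(\lambda^4+|q|+|y|^2)$, where $\dot x_y$ is linear in $y$, $\ \dot x_y(\theta_j)=\ell_j(y)$ and $cx_1'(\theta_j)=1$. The harmonic extension $w_1$ of $\gamma_0'(x_0)x_1$ satisfies*
$$w_1=\text{const}+\gamma_0'(\theta_j)\bar\zeta+O(|\zeta|^2).\tag{4.7}$$

*Proof.* For admissible $V$, Lemma 7 shows that $p=0$ is critical for $G_V$. The Hessian has $\alpha$-block $2\pi I$ and no mixed terms. The off-diagonal entries of its $s$-block are $-\pi c^2\sin^{-2}((\theta_j-\theta_l)/2)$.

By Lemma 8 with $n=1$, we can make the diagonal of the $s$-block any constant. Its eigenvalue on the vector $(e^{in\theta_j})_j$, $0\le n<k$, is then $\text{const}+2\pi c^2n(k-n)$, because
$$\sum_{j=1}^{k-1}\frac{\sin^2(n\theta_j/2)}{\sin^2(\theta_j/2)}=n(k-n).$$
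Choose the constant so that this eigenvalue vanishes for $n=1$ and $n=k-1$. The kernel of the Hessian is then exactly the plane $\{s_j=\ell_j(y),\ \alpha=0\}$. Change $\varphi_1,\dots,\varphi_{2k}$ linearly so that this is the coordinate plane $(y,0)$. Then (a) holds, and $p'=O(|y|^2)$ at $\lambda=0$.

For $n\ge2$, Lemma 8 preserves the Hessian and changes $G_V(y,p'(y))$ by
$$\text{const}+\sum a_j\ell_j(y)^{n+1}+O(|y|^{n+2}).$$
We can thus remove the Taylor terms of degrees $3,\dots,k-1$ in turn. Call the resulting polynomial $V_{0,0}$.

By the last assertion of Lemma 8, the map from $V$ to the Taylor terms of degrees $1,\dots,k-1$ is a submersion at $V_{0,0}$, on a suitable finite-dimensional space. The implicit function theorem gives $V_{\lambda,q}$ and (b).

In (c), only the claims on $x_1$ and $w_1$ remain. Take $q=0$ and $y=0$. By (b) and Lemma 6, the harmonic extension $(w,\lambda\hat h)$ of $\gamma\circ x_p$ is conformal:
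$$\partial w\,\partial\bar w+\lambda^2(\partial\hat h)^2=0,\qquad w=f+\lambda^2w_1+O(\lambda^4),\qquad \hat h=h+O(\lambda^2).$$
Here $\partial=\partial_\zeta$. Rotate so that $\gamma_0'(\theta_j)=1$. Then $\partial f=\zeta^2+O(\zeta^3)$ and $\partial h=-i\zeta+O(\zeta^2)$.

The coefficient of $\lambda^2$ gives $\partial\bar w_1(0)=1$. The coefficient of $\lambda^4$, evaluated at $\zeta=0$, gives $\partial w_1(0)\,\partial\bar w_1(0)=0$. This proves (4.7). Restriction to real $\zeta$ gives $cx_1'(\theta_j)=1$. ∎

We now fix
$$q(y)=\lambda^{28}P(y/\lambda^3)^2,\qquad \gamma=(\gamma_0,\lambda V_{\lambda,q}).$$
The coefficients of $q$ are $O(\lambda^4)$. For $t\in\mathcal N$, impose on $(r,p')\in\mathbb C\times\mathbb C^{2k-2}$ the equations
$$y=\lambda^3\big(Y(t)+r\nu(t)\big),\qquad \mu_3=\dots=\mu_{2k}=0,\qquad \nu_1\mu_1+\nu_2\mu_2=0.\tag{4.8}$$
They say that $F$ is critical in $p'$ and $r$. After eliminating $p'$, formula (4.6) reads
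$$F=\text{const}+\lambda^{30}\big(P(Y+r\nu)^2+O(\lambda^{3k-28})\big).$$
Hence (4.8) has a solution, holomorphic in $t$, with
$$r=O(\lambda^{3k-28}),\qquad F=\text{const}+O(\lambda^{3k}).\tag{4.9}$$
The Hessian of $F$ in $(r,p')$ has inverse $O(\lambda^{-30})$. This is our approximate family.

## 5. Continuation along complex contours

We perturb the curve to $\gamma_U=\gamma+(0,0,U)$. Here $U:\mathcal C\to\mathbb C$ is real and small in the norm $\|U\|=\|U\|_{C^{20}}$. It will be holomorphic only near $\mathbb T$. We write $\gamma_U'$ for the Wirtinger derivative $\partial\gamma_U/\partial x$.

For $t\in\mathcal N$ and small $e\in\mathbb C^J$, define an embedded contour $\vartheta:\mathbb T\to\mathcal C$ by
$$\vartheta(\theta_j+c\lambda u)=\theta_j+c\lambda\big(\zeta_j(t,u)+e_j\beta(u)\big)\qquad(j\in J,\ |u|\le u_0),$$
and $\vartheta(\omega)=\omega$ elsewhere. Put
$$\mathcal H_\vartheta v(\omega)=\frac1{2\pi}\,\mathrm{p.v.}\!\int v(\omega')\cot\frac{\vartheta(\omega)-\vartheta(\omega')}2\,d\vartheta(\omega'),$$
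$$\Lambda_\vartheta=\partial_\omega\mathcal H_\vartheta,\qquad M_\vartheta v=\frac1{2\pi}\int v\,d\vartheta .$$
The residue theorem gives $\mathcal H_\vartheta e^{in\vartheta}=-i\operatorname{sgn}(n)e^{in\vartheta}$. These exponentials span a dense subspace. So $\mathcal H_\vartheta^2=-1+M_\vartheta$, and $\Lambda_\vartheta$ is symmetric for the bilinear $L^2$ pairing. Also $\Lambda_\vartheta(v\circ\vartheta)=(\Lambda v)(\vartheta)\vartheta'$ when $v$ is holomorphic in a strip containing the contour.

On this contour, (4.1) becomes
$$\langle\gamma_U'(x),\Lambda_\vartheta(\gamma_U\circ x)\rangle=\sum_l\mu_l\varphi_l(\vartheta)\vartheta',\qquad \int(x-x_0\circ\vartheta)\varphi_l(\vartheta)\,d\vartheta=p_l.\tag{5.1}$$
For $j\in J$ and $|u|\le\pi/(c\lambda)$, put $c_j=\theta_j+\lambda^2x_1(\theta_j)$ and
$$X_j(t,u)=\frac{x(\theta_j+c\lambda u)-c_j}{\lambda^3},\qquad \tau_j(t)=X_j(t,0),$$
$$m_j(t,u)=\frac c{\lambda^2}\,\Lambda_\vartheta(\gamma_U^3\circ x)(\theta_j+c\lambda u),$$
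where $\gamma_U^3$ is the third component of $\gamma_U$.

We use $e$ to make the contour pass through a critical point of $x$. Let $\chi_j\in[0,1]$ be a smooth even function of $\operatorname{Im}\sigma_j(t)$, equal to $0$ for $|\operatorname{Im}\sigma_j|\le2$ and to $1$ for $|\operatorname{Im}\sigma_j|\ge3$. We impose
$$(1-\chi_j)e_j+\chi_j\,\frac{\partial_uX_j(t,0)}{2\zeta_j(t,0)}=0.\tag{5.2}$$
On the support of $\chi_j$ we have $\zeta_j(t,0)=\pm i$.

For $U=0$, the map $x=x_p\circ\vartheta$ solves (5.1), with the same multipliers as before. Take $p=p(t)$ from (4.8). Proposition 9(c) gives, for bounded $\zeta$,
$$\lambda^{-3}\big(x_p(\theta_j+c\lambda\zeta)-c_j\big)=\sigma_j(t)+Q(\zeta)+O(\lambda).$$
Since $Q'(\pm i)=0$ and $Q''=2\zeta$, equation (5.2) has a solution $e=O(\lambda)$, with Jacobian close to the identity.

**Lemma 10.** *There is an integer $N_0$, independent of $k$, such that for $\|U\|\le\lambda^{2N_0}$ and $t\in\mathcal N$ this solution continues to a locally unique solution $(x,\mu,r,p',e)$ of (4.8), (5.1), (5.2), with $x-\mathrm{id}\in H^8$. The solution, the functions $X_j,m_j$ (in $C^6$ with respect to $u$), and the energy*
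$$\mathcal A_U(t)=\tfrac12\int\langle\gamma_U\circ x,\Lambda_\vartheta(\gamma_U\circ x)\rangle\,d\omega$$
*have derivatives in $(U,t)$ of order at most six bounded by $\lambda^{-N_0}$. Replacing $t$ by $\bar t$ conjugates the solution.*

*Proof.* Call a bound *polynomial* if it is $C\lambda^{-n}$ with $n$ independent of $k$. The kernel of $\mathcal H_\vartheta-\mathcal H_{\mathrm{id}}$ is smooth, and each of its derivatives in $\omega,\omega',t,e$ is polynomially bounded. The same is therefore true of the derivatives of order at most seven of our system, whose first equation is viewed as a map from $H^8$ to $H^7$. By the contraction proof of the implicit function theorem, it suffices to bound the inverse of the linearization at $U=0$ polynomially.

The contour differs from $\mathbb T$ on a union $I$ of intervals of length $O(\lambda)$. After rescaling, these pieces form a compact family of embeddings. Thus the kernel of $\mathcal H_\vartheta-\mathcal H_{\mathrm{id}}$ vanishes if $\omega,\omega'\notin I$, and is always at most
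$$\frac{C\,1_I(\omega')}{\lambda+|\omega-\omega'|}+\frac{C\lambda}{(\lambda+|\omega-\omega'|)^2}.$$
Its absolute integral in $\omega'$ is at most $C\lambda/(\lambda+\operatorname{dist}(\omega,I))$. Hence
$$\|(\mathcal H_\vartheta-\mathcal H_{\mathrm{id}})g\|_{L^2}\le C\lambda^{1/2}\|g\|_{L^\infty}.\tag{5.3}$$

Commuting $\gamma'(x)$ past $\mathcal H_\vartheta$, we can write the linearized left side of the first equation in (5.1) as
$$a_0(\vartheta)(\mathcal H_\vartheta v)'+\vartheta'\Big[a_1(\vartheta)\mathcal H_\vartheta v+a_2(\vartheta)v+\int a_3(\vartheta,\vartheta(\omega'))v(\omega')\,d\vartheta(\omega')\Big].$$
The coefficients are holomorphic in fixed strips and converge as $\lambda\to0$. Moreover $a_0\ne0$.

Make the invertible substitution $v=(\mathcal H_\vartheta+M_\vartheta)g$, so that $\mathcal H_\vartheta v=-g+M_\vartheta g$. Now use (5.3), the embedding $H^1\subset L^\infty$, and the fact that $\vartheta'$ is bounded and tends to $1$ in $L^2$. They show that the linearization of (5.1) in $(g,\mu)$ converges in operator norm, from $H^1\times\mathbb C^{2k+3}$ to $L^2\times\mathbb C^{2k+3}$, to the invertible planar one.

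Its inverse is therefore bounded. Solving the equation for $g'$ and differentiating gives polynomial bounds in $H^8$.

After $(x,\mu)$ is eliminated, the linearization of (4.8) and (5.2) is block triangular, because $\mu$ does not depend on $e$ when $U=0$. Both diagonal blocks were inverted above with polynomial bounds. The conjugation symmetry follows from uniqueness. ∎

**Limits and bounds.** As $\lambda\to0$, uniformly in $U$,
$$X_j\to X_j^0,\qquad m_j\to-2\zeta_j\,\partial_u\zeta_j\qquad\text{in }C^5\text{ on compact sets of }(t,u).\tag{5.4}$$
The second limit follows from (3.1). Proposition 9(c) and Lemma 10 also give, on the whole contour,
$$|\operatorname{Im}X_j|+|\nabla_tX_j|\le C,\qquad |m_j|+|\nabla_tm_j|\le C(1+|u|),\qquad |X_j|\ge|u|^3/C-C.\tag{5.5}$$
If $\operatorname{Im}\sigma_j\ge3$ and $|u|\le\frac14$, then (5.2) gives
$$X_j=\tau_j-iu^2\kappa_j(t,u),\qquad \kappa_j\to1+iu/3\ \text{ in }C^3.\tag{5.6}$$

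**Domains.** For $0\le\delta\le\frac1{100}$ define
$$S^\delta=\{x\in\mathcal C:\ d_j^\pm(\lambda^{-3}(\tilde x-c_j))>\delta\text{ for both signs, all }j\in J,\text{ and all lifts }\tilde x\text{ of }x\},$$
$$\mathcal T_U^\delta=\{t\in\mathcal N:\ d_j^\pm(\tau_j(t))>\delta\text{ for both signs and all }j\in J\}.$$
Both contain $\mathbb T$. For small $\delta$ and $\lambda$, the domain $\mathcal T_U^\delta$ is a small perturbation of $\mathcal T_0$. It has the boundary structure of Lemma 2, with bounds independent of $k$.

For $t\in\mathcal T_U^\delta$, Lemma 3 and (5.4)–(5.6) give
$$d_j^+(X_j)\ge\begin{cases}d_j^+(\tau_j)+u^2/2&\text{if }\operatorname{Im}\sigma_j\ge3\text{ and }|u|\le\frac14,\\ 1/40&\text{otherwise.}\end{cases}\tag{5.7}$$
The conjugate statement holds for $d_j^-$. For large $|u|$, and for the other lifts, we use that $\operatorname{Im}X_j$ is bounded while $R_j\to\infty$. Consequently
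$$t\in\mathcal T_U^\delta\ \Longrightarrow\ x(\mathbb T)\subset S^\delta .$$

**Lemma 11.** *Suppose $U$ is holomorphic on $S^\delta$. Then $p$ and $\mathcal A_U$ are holomorphic on $\mathcal T_U^\delta$, and so is $\tau_j$ where $|\operatorname{Im}\sigma_j|>3$. For $t\in\mathcal T_U^\delta$, the derivative of $\mathcal A_U(t)$ in a direction $W$ that is holomorphic on $S^\delta$ is*
$$L_UW(t)=\int W(x)\,\Lambda_\vartheta(\gamma_U^3\circ x)\,d\omega=\lambda^3\int W(c_j+\lambda^3X_j)\,m_j\,du.\tag{5.8}$$
*For every $W$ holomorphic on $S^\delta$, this integral is holomorphic in $t\in\mathcal T_U^\delta$.*

*Proof.* Near the solution, (5.1) is a holomorphic system. It determines $(x,\mu)$ and the energy as holomorphic functions of $(p,\vartheta)$.

The system is invariant under simultaneous reparametrization of $x$ and $\vartheta$. So for a real smooth function $\xi$, the variation $\delta\vartheta=\xi\vartheta'$ gives $\delta x=\xi x'$ and changes neither $\mu$ nor the energy. By complex linearity the same holds for complex $\xi$. This covers every variation of the contour.

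Thus $\mu$ and the energy are locally holomorphic functions of $p$ alone. Then (4.8) shows that $p(t)$ and $\mathcal A_U(t)$ are holomorphic. Where $x'(\theta_j)=0$, a variation of the contour does not change $x(\theta_j)$ to first order, so $\tau_j$ is holomorphic too.

When $U$ varies, the first variation of the energy is (5.8) plus $\sum\mu_l\,\delta p_l$. This sum vanishes by (4.8). For the last claim, which is local in $t$, cut $W$ off outside a neighborhood of $x(\mathbb T)$. Split it as a complex combination of two real functions, and differentiate the holomorphic functions $\mathcal A_U$ in these two directions. ∎

## 6. Solving the linearized equation

**Proposition 12.** *There are $\delta_0>0$ and integers $D$ and $N\ge2N_0$, all independent of $k$, with the following property. Let $k>D$, $\ 0\le\delta\le\delta_0$ and $\|U\|\le\lambda^N$, with $U$ holomorphic on $S^\delta$. For every holomorphic $\psi\in C^{1/4}(\mathcal T_U^\delta)$ there is a holomorphic function $W$ on $S^\delta$ such that*
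$$L_UW=\psi+\text{const},\qquad \sup_{S^{\delta+\eta}}|W|\le C\lambda^{-3D-3}\eta^{-1}\|\psi\|_{C^{1/4}}\quad(0<\eta\le\delta_0).$$
*If $\psi$ is real, $W$ can be chosen real.*

*Proof.* Write $\mathcal T=\mathcal T_U^\delta$ and normalize $\|\psi\|_{C^{1/4}}=1$. It suffices to find $W$ with the stated bound for which $\psi-L_UW$, modulo constants, has $C^{1/4}$ norm at most $\frac12$. Iteration then gives a geometric series. Reality follows by averaging $W$ with $\overline{W(\bar x)}$.

We use the Plemelj–Privalov estimates [16]. The Cauchy integral of a $C^a$ density, $0<a<1$, on a closed piecewise smooth curve without cusps is $C^a$ up to the curve. Its $n$th derivative is $O(\mathrm{dist}^{a-n})$ for $n\ge1$. The same holds on an arc if the density vanishes at the endpoints.

**Step 1: splitting among the edges.** Choose a polynomial $\psi_0$ in $e^{it}$, of fixed degree and with bounded coefficients, that agrees with $\psi$ at the corners of $\mathcal T$. Put $\tilde\psi=\psi-\psi_0$. Cauchy's formula gives
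$$\tilde\psi=\sum_E\psi_E,\qquad \psi_E(t)=\frac1{4\pi i}\int_E\tilde\psi(t')\cot\frac{t'-t}2\,dt',$$
where $E$ runs over the oriented edges of $\mathcal T$. We treat the $j$th upper edge and drop the index $j$ from $X,\tau,m,\kappa$. The lower edges are handled by conjugation.

**Step 2: Abel inversion.** Put $d=d_j^+-\delta$ and $\hat m(t)=m(t,0)\kappa(t,0)^{-1/2}$. Near $E$, the function $\hat m$ is close to $2i$. The map $\tau$ is injective there and sends $E$ to an arc of the curve $\{d=0\}$. On $\{d>0\}$ define
$$g(x)=\frac1{2\pi i}\int_E\frac{\tilde\psi(t')}{\hat m(t')}\,\frac{d\tau(t')}{\tau(t')-x},\qquad Z(x)=\frac i\pi\int_{\mathbb R}g'(x-iv^2)\,dv .$$
The density vanishes at the ends of $E$. Hence $|g^{(n)}|\le Kd^{1/4-n}$ for $n=1,2,3$, and $|g^{(n)}|\le K|x|^{-1-n}$ for large $|x|$. Integrating, we get for $n=0,1,2$
$$|Z^{(n)}|\le Kd^{-1/4-n},\qquad |Z^{(n)}(x)|\le K|x|^{-3/2-n}\quad(|x|\ge K).\tag{6.1}$$
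Polar coordinates in the $(u,v)$-plane give
$$\int_{\mathbb R}Z(x-iu^2)\,du=i\int_0^\infty g'(x-ir)\,dr=g(x).$$
By scaling and analytic continuation in $\kappa$,
$$\int_{\mathbb R}Z(x-i\kappa u^2)\,du=\kappa^{-1/2}g(x)\qquad\text{for }\kappa\text{ near }1.\tag{6.2}$$
Set
$$W_E(x)=\lambda^{-3}\sum_{n\in\mathbb Z}Z\big(\lambda^{-3}(x-c_j+2\pi n)\big).$$
By (6.1), $W_E$ is holomorphic on $S^\delta$ and bounded by $C\lambda^{-3}\eta^{-1/4}$ on $S^{\delta+\eta}$.

**Step 3: the error is more regular.** We claim that
$$|\nabla(L_UW_E-\psi_E)|\le K\operatorname{dist}(t,\partial\mathcal T)^{-1/4}.\tag{6.3}$$
It is essential that $K$ does not depend on $k$.

Insert $W_E$ in (5.8). By (5.5) and (6.1), the terms with $n\ne0$ contribute $O(\lambda^{9/2}\lambda^{-2})$ in $C^1$. The remaining term is $\int Z(X)m\,du$. Its part with $|u|\ge u_1$ has $C^1$ norm at most $Cu_1^{-5/2}$. Choose $u_1$, depending on $k$, to make this at most $1$.

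On $\frac14\le|u|\le u_1$, use (5.4), (5.7) and (6.1). For small $\lambda$, the integrand and its $t$-gradient are at most $K(1+|u|)^{-7/2}$, because the limiting paths do not depend on $k$.

It remains to treat $|u|\le\frac14$. Outside a fixed small neighborhood of $E$, Lemma 2 and (5.7) give $d(X)\ge1/K$, and (6.3) follows. Near $E$, we must study
$$\int_{|u|\le1/4}Z\big(\tau(t)-iu^2\kappa(t,u)\big)\,m(t,u)\,du .$$
Replace $\kappa(t,u)$ and $m(t,u)$ by their values at $u=0$. All intermediate arguments of $Z$ have $d\ge d(\tau)+u^2/2$. The $t$-gradient of the change in the integrand is therefore at most
$$K\sup\big(|u|^3|Z''|+|u||Z'|+|u||Z|\big)\le K|u|\,(d(\tau)+u^2)^{-5/4},$$
where the supremum is over those arguments. The integral of this bound is at most $Kd(\tau)^{-1/4}$, and $d(\tau(t))\ge\operatorname{dist}(t,\partial\mathcal T)/K$.

Extending the new integral to all of $\mathbb R$ adds a function of bounded $C^1$ norm. By (6.2), the result is $\hat m(t)g(\tau(t))$. Finally, $\hat m\cdot(g\circ\tau)-\psi_E$ is the integral over $E$ of $\tilde\psi(t')/2\pi i$ against the kernel
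$$\frac{\hat m(t)}{\hat m(t')}\,\frac{\tau'(t')}{\tau(t')-\tau(t)}-\frac12\cot\frac{t'-t}2 .$$
The function $\tau$ is holomorphic in $\mathcal T$ near $E$ and uniformly $C^3$, so the poles cancel. The kernel is bounded, and its $t$-gradient is at most $K/|t-t'|$. The gradient of the integral thus grows at most logarithmically at $E$. This proves (6.3).

The same estimates bound $L_UW_E-\psi_E$ at $t=0$. Integrating (6.3) in the uniformly Lipschitz domain $\mathcal T$, we conclude that the holomorphic function
$$\psi_1=\psi-L_U\sum_EW_E$$
satisfies $\|\psi_1\|_{C^{1/2}}\le K$.

**Step 4: polynomial approximation.** Split $\psi_1=\psi_++\psi_-$ into its Cauchy integrals over the upper and lower boundaries of $\mathcal T$. These are $C^{1/2}$ below the upper boundary and above the lower boundary, respectively. Put
$$\psi_2(t)=\psi_+(t-i\eta_1)+\psi_-(t+i\eta_1).$$
Then $\|\psi_2-\psi_1\|_{C^{1/4}(\mathcal T)}\le K\eta_1^{1/4}$. Fix $\eta_1<\rho/2$ so that this is at most $\frac18$.

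Choose $\delta_0$ so that, for small $\lambda$, the boundary graphs of $\mathcal T$ and $\mathcal T_0$ differ by less than $\eta_1/4$. Then $\psi_2$ is holomorphic and bounded by $K$ on the fixed annulus $\mathcal T_0+i(-\frac34\eta_1,\frac34\eta_1)$, and $\mathcal T$ lies in a fixed compact subset of this annulus.

Such functions form a normal family. By Runge's theorem and Lemma 1(b), there is a polynomial $\Pi$, of degree at most $D$ and with coefficients bounded by $K$, such that
$$\|\psi_1-\Pi\circ Y\|_{C^{1/4}(\mathcal T)}\le\tfrac14 .$$
The numbers $\eta_1$, $\delta_0$ and $D$ do not depend on $k$.

**Step 5: realizing the polynomial.** Since $D<k$, we may put
$$\dot q(y)=\Pi(y/\lambda^3)-\Pi(0),\qquad W_\Pi=\lambda^{-1}\,\partial_qV_{\lambda,q}[\dot q].$$
This is a trigonometric polynomial with coefficients $O(\lambda^{-3D-1})$. Differentiate (4.6) in $q$, and use $\partial_{p'}F=0$ and (4.9). This gives
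$$L_0W_\Pi=\text{const}+\Pi\circ Y+O(\lambda^{3k-3D}+\lambda^{3k-28})\quad\text{in }C^1(\mathcal N).$$
By Lemma 10 and (5.8), replacing $L_0$ by $L_U$ adds an error $O(\lambda^{N-N_0-3D-1})$ in $C^1$. Take $N=2N_0+3D+2$. All these errors tend to zero, so $W=W_\Pi+\sum_EW_E$ has the required properties. ∎

## 7. Proof of the theorem

### 7.1. Making the energy constant

Put $\delta^{(n)}=\delta_0(1-2^{-n})$ and $U_0=0$. We construct real functions $U_n$, holomorphic on $S^{\delta^{(n)}}$, with $\|U_n\|\le\lambda^N$. Let $\epsilon_n$ be the distance of $\mathcal A_{U_n}$ from the real constants in the supremum norm on $\mathcal T_{U_n}^{\delta^{(n)}}$. By (4.9), $\epsilon_0=O(\lambda^{3k})$.

Given $U=U_n$, write $\delta=\delta^{(n)}$ and $\eta=(\delta^{(n+1)}-\delta)/4$. The $\tau_j$ are uniformly Lipschitz, so $\mathcal T_U^{\delta+\eta}$ has distance at least $\eta/K$ from $\partial\mathcal T_U^\delta$. By Cauchy's estimates, $\mathcal A_U$ modulo constants has $C^{1/4}$ norm at most $K\epsilon_n/\eta$ there. Proposition 12 gives a real holomorphic $W$ on $S^{\delta+\eta}$ with
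$$\mathcal A_U+L_UW=\text{const}\quad\text{on }\mathcal T_U^{\delta+\eta}.$$

Multiply $W$ by a symmetric cutoff that equals $1$ on $S^{\delta+3\eta}$ and is supported in $S^{\delta+5\eta/2}$. Call the result $\widehat W$, and put $U_{n+1}=U+\widehat W$. The boundaries of these domains are at least $\lambda^3\eta/K$ apart, so
$$\|\widehat W\|\le C(\lambda^3\eta)^{-20}\lambda^{-3D-3}\eta^{-2}\epsilon_n.$$

Suppose that
$$\|U_{n+1}\|\le\lambda^N,\qquad 2\lambda^{-N_0}\|\widehat W\|<\eta.\tag{7.1}$$
Then Lemma 10 gives $\mathcal T_{U_{n+1}}^{\delta+4\eta}\subset\mathcal T_U^{\delta+3\eta}$. On the latter set, the derivative of $\mathcal A_U$ in the direction $\widehat W$ is $L_UW$. Taylor's formula yields $\epsilon_{n+1}\le\lambda^{-N_0}\|\widehat W\|^2$. Thus, for an integer $N_1\ge1$ independent of $k$,
$$\|U_{n+1}-U_n\|\le C\lambda^{-N_1}2^{N_1n}\epsilon_n,\qquad \epsilon_{n+1}\le C\lambda^{-N_1}2^{N_1n}\epsilon_n^2 .$$

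**Now fix $k>\max(N,N_1)$, subject to the conditions of Section 3, and then take $\lambda$ small.** Induction gives
$$\epsilon_n\le\lambda^{2k}2^{-2N_1n},\qquad \|U_{n+1}-U_n\|\le\lambda^k2^{-N_1n},$$
and these bounds ensure (7.1) at every step.

The limit $U$ is real and holomorphic on $S^{\delta_0}$, and $\mathcal A_U$ is constant on $\mathbb T$. The curve $\gamma_U|_{\mathbb T}$ is real-analytic. It is regular because $\gamma_0$ is.

### 7.2. The disks are minimal

For real $t$, the contour is $\mathbb T$ and the solution $x=x^t$ is real. By (4.8),
$$0=\frac d{dt}\mathcal A_U=\mu_1\frac{dy_1}{dt}+\mu_2\frac{dy_2}{dt},\qquad \mu_1\nu_1+\mu_2\nu_2=0.$$
The vectors $dy/dt=\lambda^3(Y'+o(1))$ and $\nu$ are independent, so $\mu_1=\mu_2=0$. By Lemma 6, the harmonic extension $\Sigma_t$ of $\gamma_U\circ x^t$ is weakly conformal. It depends analytically on $t$, because $p(t)$ does and the solution of (4.1) for $\gamma_U$ is analytic in $p$.

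### 7.3. The disks are embedded

Divide the third coordinate of $\Sigma_t$ by $\lambda$. By Proposition 9(c) and Lemma 10, the resulting map is
$$\big(f+\lambda^2w_1+O(\lambda^3),\ h+O(\lambda^2)\big)\quad\text{in }C^2(\overline{\mathbb D}),\tag{7.2}$$
uniformly in $t$. Here $h$ is the height function of the admissible polynomial $V_{0,0}$.

Suppose that (7.2) fails to be an embedding along a sequence $\lambda\to0$. For each term choose two distinct points with the same image, or one point, counted twice, where the differential is not injective. The map $(f,h)$ is injective, and it is an immersion away from the points $e^{i\theta_j}$. So, along a subsequence, both chosen points tend to one $e^{i\theta_j}$.

Let $\zeta,\zeta'$ be their coordinates and put $r=\max(\lambda,|\zeta|,|\zeta'|)$. We may assume $\lambda/r\to a\in[0,1]$. Rescale the source by $r$, the horizontal coordinates by $r^3$, and the vertical coordinate by $r^2$. By (3.1) and (4.7), after a translation and a rotation the maps converge in $C^1$ on the closed unit upper half-disk to
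$$\mathcal E_a(\zeta)=\big(\zeta^3/3+a^2\bar\zeta,\ \operatorname{Im}\zeta^2\big).$$
For $a>0$ this is an affine image of Enneper's surface, and hence an immersion. For $a=0$ it is an immersion away from $0$.

The map $\mathcal E_a$ is injective on the closed upper half-plane. To see this, write $\zeta=u+iv$. The third coordinate is $2uv$. For $v>0$ the second coordinate is
$$(uv)^2/v-v^3/3-a^2v.$$
This decreases strictly in $v$ when $uv$ is fixed, and it is negative when $uv=0$. For $v=0$ the last two coordinates vanish, and the first increases strictly in $u$.

The two rescaled points therefore have the same limit. Either $a=1$ or this limit has modulus $1$, so $\mathcal E_a$ is an immersion there. This contradicts the $C^1$ convergence.

Hence every $\Sigma_t$ is an embedding when $\lambda$ is small. Since $\gamma_U\circ x^t$ is injective and $x^t$ has degree one, $\gamma_U$ is injective on $\mathbb T$. Thus $\Gamma=\gamma_U(\mathbb T)$ is a Jordan curve, and it is the boundary of every $\Sigma_t$.

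### 7.4. The disks are distinct

Suppose $\Sigma_t$ and $\Sigma_{t'}$ have the same image. Both are conformal embeddings and induce the same orientation on $\Gamma$. So $x^{t'}=x^t\circ\phi$ for a Möbius transformation $\phi$. Both $x^t$ and $x^{t'}$ are uniformly close to the homeomorphism $x_0$, so $\phi$ is close to the identity.

The map
$$\phi\mapsto\Big(\int(x^t\circ\phi-x_0)\varphi_l\,d\theta\Big)_{l>2k}$$
is injective on a neighborhood of the identity that does not depend on $\lambda$. Indeed, its derivative there is close to the Gram matrix of the last three $\varphi_l$. By (4.1), the map vanishes both at $\phi$ and at the identity. Hence $\phi=\mathrm{id}$, and so $y(t)=y(t')$.

The curve $t\mapsto y(t)/\lambda^3$ is $C^1$-close to the embedding $Y$, so $t=t'$. This proves the theorem. ∎
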